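\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbf V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\van}{van}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\begin{document}
\title[Bulk universality for products of random matrices]{Bulk universality for products of independent non-Hermitian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local eigenvalue correlations in the bulk of a product of finitely many independent matrices with i.i.d.\ entries converge to those of the complex Ginibre ensemble. Earlier results required four moments of the entries to match the Gaussian ones. We assume $4+\delta$ finite moments for one factor and a finite variance for the others. Real matrices are covered away from the real axis. More generally, the result holds for an i.i.d.\ matrix multiplied by an almost arbitrary deterministic matrix. If the random factor has a Gaussian component, the correlation functions are found by a saddle-point analysis. The Gaussian component is then removed by comparing logarithmic potentials of a linearization on a randomly shifted grid.
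\end{abstract}

\maketitle

\section{Introduction}

The eigenvalues of a product of $m$ independent non-Hermitian random matrices fill the unit disc, with a density that depends on $m$ but not on the law of the entries. This paper concerns the finer question: \emph{Is the law of the entries also invisible at the scale of single eigenvalues?}

We fix $m$ and consider
\[
\mathbf X=X^{(1)}X^{(2)}\cdots X^{(m)},
\]
where the factors are independent $n\times n$ matrices and $n\to\infty$.

\begin{defi}
(i) A matrix $X$ has \emph{i.i.d.\ entries} if the $\sqrt nX_{ab}$ are independent copies of a fixed real or complex variable $\chi$ with $\E\chi=0$ and $\E|\chi|^2=1$. It satisfies \emph{condition (C)} if in addition $\E|\chi|^{4+\delta}<\infty$ for some $\delta>0$.

(ii) A random matrix with eigenvalues $\lambda_1,\dots,\lambda_n$ has \emph{Ginibre statistics at $w_0$ with density $\rho$} if the points $\zeta_i=\sqrt{\pi n\rho}\,(\lambda_i-w_0)$ satisfy
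\begin{equation}\label{eq:def}
\E\sum_{i_1,\dots,i_k\text{ distinct}}F(\zeta_{i_1},\dots,\zeta_{i_k})\longrightarrow\frac1{\pi^k}\int_{\C^k}F(\zeta)\mathcal D_k(\zeta)\,d\zeta
\end{equation}
for all $k$ and $F\in\mathcal C_c(\C^k)$. Here
$\mathcal D_k(\zeta)=\det\big[e^{\zeta_i\bar\zeta_j-|\zeta_i|^2/2-|\zeta_j|^2/2}\big]_{i,j\le k}$.
\end{defi}

For factors with i.i.d.\ entries, G\"otze and Tikhomirov \cite{GT} and O'Rourke and Soshnikov \cite{OS} identified the limiting eigenvalue density of $\mathbf X$ as
\[
\rho^m(w)=\frac{|w|^{2/m-2}}{\pi m},\qquad |w|<1 .
\]
Local laws were proved in \cite{Nem,GNT} and rates of convergence in \cite{Jal}. Products of complex Gaussian matrices are determinantal and have Ginibre statistics in the bulk \cite{AB,LW1}. Kopel, O'Rourke and Vu \cite{KOV} extended this to entries whose first four moments match the Gaussian ones, as Tao and Vu \cite{TV15} had done for $m=1$.

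For a single matrix, the matching assumption was removed by Maltsev and Osman \cite{MO} in the complex case, and by Dubova and Yang \cite{DY} and Osman \cite{Osm} in the real case. To our knowledge the problem has remained open for every $m\ge2$. It is also posed in \cite[Question 3]{LW2}, where $m$ may grow with $n$. The results for one matrix rest on a Gaussian component in every entry. They do not apply to the usual linearization of $\mathbf X$, which contains blocks of zeros.

\subsection{Universality for products of matrices with i.i.d.\ entries}
Our first result removes the matching assumption for all $m$.

\begin{thm}\label{thm:prod}
Let $X^{(1)},\dots,X^{(m)}$ be independent with i.i.d.\ entries, whose law may differ from factor to factor. Let $X^{(1)}$, with entry variable $\chi$, satisfy condition (C), and let $0<|w_0|<1$. Assume that $|\E\chi^2|<1$, or that all factors are real and $w_0\notin\R$. Then $\mathbf X$ has Ginibre statistics at $w_0$ with density $\rho^m(w_0)$.
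\end{thm}

This includes, for instance, products of random sign matrices. At the origin, on the unit circle and, for real products, on the real axis, already Gaussian factors give different limits. We do not treat these points, nor the case of growing $m$.

\subsection{Universality with a deterministic factor}
The proof uses the randomness of only one factor. Let $Z$ be a deterministic invertible matrix with singular values $z_1,\dots,z_n$. For $0<|w|^2<\frac1n\sum z_i^2$, define $y=y_Z(w)\in(0,1)$ and $\rho_Z(w)$ by
\begin{equation}\label{eq:rho}
\frac1n\sum_i\frac{z_i^2}{|w|^2+yz_i^2}=1,\qquad
\rho_Z(w)=\frac1\pi\,\frac{\sum_iz_i^2(|w|^2+yz_i^2)^{-2}}{\sum_iz_i^4(|w|^2+yz_i^2)^{-2}} .
\end{equation}
One may think of $y$ as the proportion of eigenvalues of $XZ$ of modulus larger than $|w|$. Accordingly $\pi\rho_Z=-dy/d|w|^2$.

\begin{defi}
We call $Z$ \emph{$K$-regular at $w_0$} if $\|Z\|,\|Z^{-1}\|\le n^K$ and $y_Z(w_0),\rho_Z(w_0)\ge1/K$.
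\end{defi}

\begin{thm}\label{thm:main}
Let $X$ satisfy condition (C) and fix $w_0\ne0$ and $K\geq1$. Let $Z$ be $K$-regular at $w_0$. Assume that $|\E\chi^2|<1$, or that $X,Z$ are real and $w_0\notin\R$. Then $XZ$ has Ginibre statistics at $w_0$ with density $\rho_Z(w_0)$, uniformly in $Z$.
\end{thm}

A local law for this model was obtained in \cite{XYY} under regularity assumptions on the singular values of $Z$. It is essential for us that $\|Z^{-1}\|$ may be large, because the singular values of $X^{(2)}\cdots X^{(m)}$ accumulate at zero.

\begin{cor}\label{cor:random}
Let $X$ satisfy condition (C) and let $Z$ be independent of $X$, with $\|Z^{\pm1}\|\le n^K$ with probability tending to one. Suppose that the empirical distribution of the singular values of $Z$ converges weakly in probability to a deterministic probability measure $\nu$. Let $0<|w_0|^2<\int z^2d\nu\le\infty$, and assume one of the two alternatives of Theorem \ref{thm:main}. Define $\rho$ by \eqref{eq:rho} at $w_0$, with averages replaced by $\nu$-integrals. Then the points $\sqrt{\pi n\rho}\,(\lambda_i(XZ)-w_0)$ converge in distribution to the Ginibre point process.
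\end{cor}

An example is the quotient $XY^{-1}$ of two independent matrices with i.i.d.\ entries, for which $\rho=\pi^{-1}(1+|w_0|^2)^{-2}$.

\subsection{Idea of the proof}
We borrow the grid argument of Jalowy \cite{Jal}. There, Gaussian products are analysed by a saddle-point approximation. General products are analysed through the logarithmic potential of a matrix that is linear in the entries, and a randomly shifted grid turns pointwise estimates on this potential into estimates on eigenvalues.

We use a smaller linearization. Eliminating all but one block of the cyclic block matrix of \cite{Jal} gives, for $\mathbf X=XZ$,
\[
\det(\mathbf X-w)=\det Z\cdot\det(X-wZ^{-1}).
\]
Every entry of the pencil $X-wZ^{-1}$ is random, so the partial Schur method of \cite{MO} can be adapted to it. This is done in Section \ref{sec:gauss}. We take the variance of the Gaussian component as large as $n^{-\eps}$, so that norm bounds suffice where \cite{MO} uses local laws for several resolvents. The price of the smaller linearization is the unbounded deformation $wZ^{-1}$, for which we prove the necessary estimates in Section \ref{sec:iid}. There we also exchange a real Gaussian component for a complex one, so the real case needs no separate exact formula.

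Constants $c,C$ do not depend on $n$ and may change from line to line. We write $\van(w)=\prod_{i<j}(w_j-w_i)$ and, in block form,
\[
\V(B)=\begin{pmatrix}0&B\\B^*&0\end{pmatrix},\qquad E_1=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad E_2=\begin{pmatrix}0&0\\0&1\end{pmatrix}.
\]

\section{Products with a Gaussian component}\label{sec:gauss}

Fix $k$ and let $\eps>0$ be small in terms of $k$. Put $t=n^{-\eps}$ and $\tau=t/n$. We write $O_*(a)$ for a quantity bounded by $Cn^{C_0\eps}a$, where $C_0$ depends only on $k$. Let $G$ have independent standard complex Gaussian entries. For deterministic $n\times n$ matrices $A$ and $T$, set
\[
M=M(w)=A-wT,\qquad \ell(x,w)=\log\det(M^*M+x)-\frac x\tau,\qquad L(w)=\max_{x\ge0}\ell(x,w).
\]
The function $\ell$ is strictly concave in $x$. Let $x_*$ be its maximum point for $w=1$. The subscripts $x,w,\bar w$ denote derivatives.

\begin{prop}\label{prop:gauss}
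Suppose that $T$ is invertible, $\|A\|\le n^\eps$, $x_*\ge n^{-3\eps}$ and $\varsigma:=L_{w\bar w}(1)/n\ge c$. Then the $k$-point correlation function of the zeros of $\det(A+\sqrt\tau G-wT)$ satisfies
\[
p_k(w_1,\dots,w_k)=\Big(\frac{n\varsigma}\pi\Big)^k\big(\mathcal D_k(\zeta)+o(1)\big),\qquad w_j=1+\frac{\zeta_j}{\sqrt{n\varsigma}},
\]
uniformly in $A$, $T$ and in $\zeta$ from a compact set.
\end{prop}

The starting point is an exact formula. A \emph{compression} of $(A,T)$ is a pair $(U^*AV,U^*TV)$ with isometries $U,V\in\C^{n\times N}$ and $n-k\le N\le n$. We define $M,\ell,L$ for a compression as above, with the same $\tau$. The \emph{deflation} of $(A,T)$ by a unit vector $v$ is the compression in which $V$ spans $v^\perp$ and $U$ spans $(Tv)^\perp$. It preserves the invertibility of $T$. Let $dv$ be the volume measure on the projective space of $\C^N$, of total mass $\pi^{N-1}/(N-1)!$.

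\begin{lem}\label{lem:exact}
Let $(A_0,T_0)=(A,T)$ and let $(A_j,T_j)$ be the deflation of $(A_{j-1},T_{j-1})$ by $v_j$. Then
\[
p_k(w)=|\van(w)|^2\int\Phi(A_k,T_k)\prod_{j=1}^k\frac{e^{-\|M_{j-1}(w_j)v_j\|^2/\tau}}{(\pi\tau)^{n-j+1}}\|T_{j-1}v_j\|^{2j}\,dv_j ,
\]
where $\Phi(A,T)=\E\prod_{j\le k}|\det(M(w_j)+\sqrt\tau G)|^2$. With $\mathbf M=\diag(M(w_j))_{j\le k}$,
\begin{equation}\label{eq:dual}
\Phi(A,T)=\frac1{(\pi\tau)^{k^2}}\int_{\C^{k\times k}}e^{-\tr QQ^*/\tau}\det\begin{pmatrix}\mathbf M&-Q\otimes1\\Q^*\otimes1&\mathbf M^*\end{pmatrix}dQ .
\end{equation}
\end{lem}

For $T=1$ these are the formulas used in \cite{MO}. Deflation goes back to \cite{EKS}, and for the duality \eqref{eq:dual} see \cite{Gre}.

\begin{proof}
Let $Y=A+\sqrt\tau G$. The zeros are almost surely simple and correspond to the solutions $(w,[v])$ of $(Y-wT)v=0$. At a solution, let $(Y',T')$ be the deflation of $(Y,T)$ by $v$. The derivative $(\dot w,\dot v)\mapsto-\dot wTv+(Y-wT)\dot v$ on $\C\times v^\perp$ is block triangular, with real Jacobian $\|Tv\|^2|\det(Y'-wT')|^2$. For the same reason,
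\begin{equation}\label{eq:factor}
|\det(Y-w'T)|=|w-w'|\,\|Tv\|\,|\det(Y'-w'T')|\qquad(w'\in\C).
\end{equation}
For fixed $v$, the matrix $Y'$ is independent of $Yv$ and has the law of $A'+\sqrt\tau G$ in dimension $n-1$. Let $\Lambda$ and $\Lambda'$ be the zero sets of the two pencils. For $\varphi\ge0$ the Kac--Rice formula gives
\[
\E\sum_{\lambda\in\Lambda}\varphi(\lambda,\Lambda\setminus\{\lambda\})=\iint\frac{e^{-\|M(w)v\|^2/\tau}}{(\pi\tau)^n}\|Tv\|^2\,\E\big[|\det(Y'-wT')|^2\varphi(w,\Lambda')\big]\,dv\,dw .
\]
Apply this $k$ times. In step $j$, use \eqref{eq:factor} for the $j-1$ determinants created earlier. This proves the first claim.

For the second, write the product of determinants as the Berezin integral of
\[
\exp\sum_j\big(\bar\psi_j(M(w_j)+\sqrt\tau G)\psi_j+\bar\phi_j(M(w_j)+\sqrt\tau G)^*\phi_j\big).
\]
Averaging over $G$ produces the factor $\exp(-\tau\sum_{j,l}(\bar\psi_j\phi_l)(\bar\phi_l\psi_j))$. This is also the average of $\exp\sum_{j,l}(-Q_{jl}\bar\psi_j\phi_l+\bar Q_{jl}\bar\phi_l\psi_j)$ over the Gaussian weight in \eqref{eq:dual}. Integrating out the Grassmann variables gives \eqref{eq:dual}.
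\end{proof}

Let $H=(M^*M+x)^{-1}$ and $\tilde H=(MM^*+x)^{-1}$. Differentiation gives
\begin{gather*}
\ell_x=\tr H-1/\tau,\qquad \ell_{xx}=-\tr H^2,\qquad \ell_w=-\tr HM^*T,\\
\ell_{xw}=\tr H^2M^*T,\qquad\ell_{ww}=-\tr(HM^*T)^2,\qquad\ell_{w\bar w}=x\tr HT^*\tilde HT\ge0 .
\end{gather*}
Put $h=-\ell_{xx}(x_*,1)$. From $\tau\tr H=1$ we get $x_*\le t$ and $1/n\le\tau^2h\le1$. At $(x_*,1)$ we have
\begin{equation}\label{eq:L2}
L_w=\ell_w,\qquad L_{ww}=\ell_{ww}+\ell_{xw}^2/h,\qquad n\varsigma=L_{w\bar w}=\ell_{w\bar w}+|\ell_{xw}|^2/h .
\end{equation}
Although $T$ is unbounded, the identity $T=(A-M)/w$ yields, for $|w-1|\le1/2$,
\begin{equation}\label{eq:rel}
T^*T\le C(M^*M+n^{2\eps}),\qquad TT^*\le C(MM^*+n^{2\eps}).
\end{equation}

\begin{lem}\label{lem:stab}
Assume $\|A\|\le n^\eps$ and $x_*\ge n^{-3\eps}$. Let $\ell',\ell''$ belong to any two compressions. For $x_*/2\le x\le2x_*$ and $|w-1|\le n^{-1/4}$ we have $\ell'_{xx}\le-n$, the derivatives of $\ell'$ of orders one to four are $O_*(n)$, and those of $\ell''-\ell'$ are $O_*(1)$.
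\end{lem}

\begin{proof}
Let $R=(\V(M)-i\sqrt x)^{-1}$, so that $\det(M^*M+x)=|\det R|^{-1}$. Each derivative of $\log\det(M^*M+x)$ is a linear combination, with coefficients $O_*(1)$, of traces of products of
\[
R,\qquad R\V(T)E_2=w^{-1}(R\V(A)-1-i\sqrt xR)E_2,
\]
and the analogous matrix $R\V(T)E_1$. All of these have norm $O_*(1)$. By the Schur complement formula, a compression changes $R$ (extended by zero) by a matrix of bounded rank. The same holds for $A,E_1,E_2$. Hence the traces are $O_*(n)$ and change by $O_*(1)$. Finally $\tr H'\ge1/(2\tau)-O_*(n^{3/4})\ge n$, and so $\tr H'^2\ge n$.
\end{proof}

By the implicit function theorem, the maximum point of $\ell'(\cdot,w)$ is $x_*+O_*(|w-1|+1/n)$, and the third derivatives of $L'$ are $O_*(n)$ for $|w-1|\le n^{-1/4}$. From now on we assume the hypotheses of Proposition \ref{prop:gauss} and $w=1+O(n^{-1/2})$. If $h$ and $\varsigma$ are computed for a compression and at the point $w$, they change by a factor $1+O_*(n^{-1/2})$. Moreover
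\begin{equation}\label{eq:diff}
L''(w)-L'(w)=(\ell''-\ell')(x_*,1)+O_*(n^{-1/2}),
\end{equation}
because the left side lies between the values of $\ell''-\ell'$ at the two maximum points. We now evaluate the two kinds of integrals in Lemma \ref{lem:exact}.

\begin{lem}\label{lem:sphere}
Let $(A',T')$ be a compression of size $N>n-k$ with $T'$ invertible, and let $L''$ belong to its deflation by $v$. For $j\le k$, uniformly in the compression,
\[
\int\frac{e^{-\|M'(w)v\|^2/\tau}}{(\pi\tau)^N}\Big(\|T'v\|^2e^{L''(w)-L'(w)}\Big)^jdv=\frac{e^{-L'(w)}(\tau^2hn\varsigma)^j}{\pi\sqrt{2\pi\tau^2h}}\,(1+o(1)).
\]
\end{lem}

\begin{proof}
We drop the single primes, and evaluate $H,\tilde H,h,\varsigma$ at $w$ and at the maximum point $x$ of $\ell(\cdot,w)$. Let $p$ be the density at $1$ of the squared norm of a complex Gaussian vector with covariance $\tau H$. Polar coordinates and Fourier inversion give
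\begin{equation}\label{eq:contour}
\int\frac{e^{-\|Mv\|^2/\tau}}{(\pi\tau)^N}dv=\frac{e^{x/\tau}\det H}\pi\,p=\frac1{\pi\tau}\cdot\frac1{2\pi i}\int_{x-i\infty}^{x+i\infty}e^{-\ell(z,w)}dz .
\end{equation}
The contour passes through the saddle point. For $z=x+iu$ with $|u|\le n^{-2/5}$ we have $\ell(z,w)=L(w)+hu^2/2+O_*(n^{-1/5})$. Since $\|H\|\le1/x$, concavity of the logarithm gives
\[
|e^{L(w)-\ell(z,w)}|=\det(1+u^2H^2)^{-1/2}\le(1+u^2/x^2)^{-x^2h/2},
\]
so the rest of the contour is negligible. Hence $p=(2\pi\tau^2h)^{-1/2}(1+o(1))\ge1/3$. This is the claim for $j=0$.

Let $\mathsf P$ be the probability measure proportional to $e^{-\|Mv\|^2/\tau}dv$. Let $B$ be Hermitian with $\|H^{1/2}BH^{1/2}\|=O_*(1)$, and let $\lambda=\pm n^{-1/2}$. Apply the first equality in \eqref{eq:contour} with $H_\lambda=(H^{-1}-\lambda B)^{-1}\ge H/2$ in place of $H$. The corresponding value $p_\lambda$ is a density of a sum of independent exponential variables, so $p_\lambda\le1/(\tau\|H_\lambda\|)\le2n$. Therefore
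\[
\int e^{\lambda v^*Bv/\tau}d\mathsf P=\frac{p_\lambda}p\det(1-\lambda HB)^{-1}\le6n\,e^{\lambda\tr HB+O_*(1)} .
\]
As $|\lambda|/\tau\ge\sqrt n$, it follows that
\begin{equation}\label{eq:conc}
v^*Bv=\tau\tr HB+O_*(n^{-1/2})\qquad\text{in }L^r(\mathsf P)\text{ for each fixed }r .
\end{equation}
Next use Jacobi's identity for complementary minors of $\V(M)-i\sqrt x$, with the vectors $(Tv/\|Tv\|,0)$ and $(0,v)$. It gives
\[
\|Tv\|^2e^{\ell''(x,w)-\ell(x,w)}=x\,(v^*T^*\tilde HTv)(v^*Hv)+|v^*T^*MHv|^2 .
\]
By \eqref{eq:rel}, the estimate \eqref{eq:conc} applies to these three quadratic forms, after splitting the last into real and imaginary parts. So in every $L^r(\mathsf P)$ the right side equals
\[
\tau^2(h\ell_{w\bar w}+|\ell_{xw}|^2)+o(1)=\tau^2hn\varsigma+o(1).
\]
The main term is at least $\varsigma$. By Lemma \ref{lem:stab} and \eqref{eq:diff}, we may replace $\ell''-\ell$ by $L''-L$.
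\end{proof}

\begin{lem}\label{lem:dets}
Uniformly over all compressions,
\[
\Phi(A',T')=\frac{(2\pi)^{k/2}}{(\tau^2h)^{k^2/2}}\Big(\frac{\mathcal D_k(\zeta)}{|\van(\zeta)|^2}+o(1)\Big)\prod_{j=1}^ke^{L'(w_j)} .
\]
\end{lem}

\begin{proof}
The function $\mathcal D_k/|\van|^2$ is continuous, so we may drop the primes and use the values $x_*,h,\varsigma$ of the compression. Let $M=M(1)$ and $\Theta=\diag(w_j-1)=O(n^{-1/2})$. Omitting tensor signs, the matrix in \eqref{eq:dual} is $\mathcal A+\mathcal B$, where
\[
\mathcal A=\begin{pmatrix}M&-Q\\Q^*&M^*\end{pmatrix},\qquad\mathcal B=-\begin{pmatrix}\Theta T&0\\0&\bar\Theta T^*\end{pmatrix}.
\]
We have $\mathcal A^*\mathcal A=\diag(M^*M+QQ^*,\,MM^*+Q^*Q)$. Write $Q=P^{1/2}U$ with $U$ unitary and $P=x_*+Y$ positive. Then
\[
dQ=\frac{\pi^{k(k+1)/2}}{\prod_{j<k}j!}\,dY\,dU,\qquad e^{-\tr QQ^*/\tau}\det\mathcal A=e^{\tr\ell(P,1)},
\]
where $dU$ is the Haar probability measure.

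We first remove the region $\|Y\|>n^{-1/5}$. By \eqref{eq:rel}, with $r=Cn^{-1/2+2\eps}$,
\[
(\mathcal A+\mathcal B)^*(\mathcal A+\mathcal B)\le(1+n^{-1/2})\mathcal A^*\mathcal A+(1+n^{1/2})\mathcal B^*\mathcal B\le(1+Cn^{-1/2})(\mathcal A^*\mathcal A+r).
\]
So the integrand is bounded in modulus by $\exp(\tr\ell(P+r,1)+O_*(\sqrt n))$. Concavity and Lemma \ref{lem:stab} give
\[
\ell(x,1)\le L(1)-cn\min\{|x-x_*|^2,\ n^{-1/5}|x-x_*|\}.
\]
Hence this region contributes at most $\exp(kL(1)-cn^{3/5})$. This is negligible, since $L(w_j)=L(1)+O_*(\sqrt n)$.

For $\|Y\|\le n^{-1/5}$, \eqref{eq:rel} gives $\|\mathcal A^{-1}\mathcal B\|=O_*(n^{-1/2})$. Thus
\[
\log\det(1+\mathcal A^{-1}\mathcal B)=\tr\mathcal A^{-1}\mathcal B-\tfrac12\tr(\mathcal A^{-1}\mathcal B)^2+O_*(n^{-1/2}).
\]
Insert $\mathcal A^{-1}=(\mathcal A^*\mathcal A)^{-1}\mathcal A^*$. The first trace equals $\tr\Theta\,\ell_w(P,1)+\tr\bar\Theta\,\ell_{\bar w}(U^*PU,1)$. In the second we may replace $Q$ by $\sqrt{x_*}U$ at a cost $O_*(\|Y\|)$. Now expand in $Y$. With $\Xi=U\bar\Theta U^*$ and derivatives taken at $(x_*,1)$, the logarithm of the integrand becomes
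\begin{multline*}
kL(1)+2\Re(\ell_w\tr\Theta)+\Re(\ell_{ww}\tr\Theta^2)+\ell_{w\bar w}\tr\Theta\Xi\\
-\frac h2\tr Y^2+\tr Y(\ell_{xw}\Theta+\overline{\ell_{xw}}\,\Xi)+O_*(n^{-1/5})(1+h\|Y\|^2).
\end{multline*}
By \eqref{eq:L2}, both $\ell_{w\bar w}\|\Theta\|^2$ and $|\ell_{xw}|^2\|\Theta\|^2/h$ are bounded. After rescaling $Y$ by $\sqrt h$, the last term therefore causes an error $o(1)$ in the integral, and the range of $Y$ may be extended to all Hermitian matrices. The Gaussian integral equals
\[
(2\pi)^{k/2}\pi^{k(k-1)/2}h^{-k^2/2}\exp\Big(\frac{\Re(\ell_{xw}^2\tr\Theta^2)+|\ell_{xw}|^2\tr\Theta\Xi}h\Big).
\]
By \eqref{eq:L2} and Taylor's formula for $L$, the total exponent is
\[
\sum_jL(w_j)-\sum_j|\zeta_j|^2+n\varsigma\tr\Theta\Xi+o(1).
\]
The claim now follows from the Harish-Chandra--Itzykson--Zuber formula
\[
\int e^{n\varsigma\tr\Theta U\bar\Theta U^*}dU=\prod_{j<k}j!\ \frac{\det[e^{\zeta_i\bar\zeta_j}]}{|\van(\zeta)|^2}.\qedhere
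\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
Insert Lemma \ref{lem:dets} into Lemma \ref{lem:exact}. Telescoping and \eqref{eq:diff} give, uniformly in $v_1,\dots,v_k$,
\[
\sum_{j=1}^kL_k(w_j)=\sum_{j=1}^k\Big(L_{j-1}(w_j)+j\,(L_j-L_{j-1})(w_j)\Big)+o(1).
\]
We can thus integrate over $v_k,\dots,v_1$, in this order, by Lemma \ref{lem:sphere}. The result is
\[
|\van(w)|^2\,\frac{(2\pi)^{k/2}}{(\tau^2h)^{k^2/2}}\cdot\frac{(\tau^2hn\varsigma)^{k(k+1)/2}}{\pi^k(2\pi\tau^2h)^{k/2}}\Big(\frac{\mathcal D_k(\zeta)}{|\van(\zeta)|^2}+o(1)\Big).
\]
Since $|\van(\zeta)|^2=(n\varsigma)^{k(k-1)/2}|\van(w)|^2$, this is the claim.
\end{proof}

\section{Matrices with independent entries}\label{sec:iid}

An event has \emph{overwhelming probability} if its complement has probability $O(n^{-Q})$ for every $Q$. We write $a\prec b$ or $a=O_\prec(b)$ if, for each $\xi>0$, $|a|\le n^\xi b$ with overwhelming probability, uniformly in all parameters. Whenever we take expectations of such bounds, the variables have polynomially bounded moments, so exceptional events can be ignored.

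We first normalize the setting of Theorem \ref{thm:main}. Multiplying $X$ by a phase and $Z$ by its inverse, we may assume $\E\chi^2\in[0,1]$. Put $T=w_0Z^{-1}$, with singular values $t_i$. The zeros of $\det(X-wT)$ are the $\lambda_i/w_0$, and we study them near $w=1$. Define $y=y(w)$ and $\mathcal L$ by
\[
\frac1n\sum_i\frac1{|w|^2t_i^2+y}=1,\qquad\mathcal L(w)=\frac1n\sum_i\log(|w|^2t_i^2+y)-y .
\]
We have $y(1)\ge1/K$ and $\frac1n\sum(|w|^2t_i^2+y)^{-2}\ge1$. By the implicit function theorem, the derivatives of $\mathcal L$ of orders one to three are bounded near $1$. Since $w\mathcal L_w=1-y$,
\begin{equation}\label{eq:sigma}
\sigma:=\mathcal L_{w\bar w}(1)=\frac{\sum t_i^2(t_i^2+y)^{-2}}{\sum(t_i^2+y)^{-2}}=\pi|w_0|^2\rho_Z(w_0)\in[c,1].
\end{equation}
In the real case we also have
\begin{equation}\label{eq:phase}
\bar T=e^{-i\varphi_0}T,\qquad\varphi_0=2\arg w_0\notin2\pi\mathbb Z .
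\end{equation}

Most estimates will be proved for the following class, which contains the truncation of $X$ used below.

\begin{defi}[Condition (T)]
A matrix with independent entries satisfies condition (T) if, for some $\kappa\in[0,1]$ and a fixed $\gamma\in(0,1/2]$, each entry $x$ satisfies
\[
\E x=0,\quad\E|x|^2=\frac1n,\quad\E x^2=\frac\kappa n,\quad\E|x|^p\le C_pn^{-2-\gamma(p-4)}\quad(p\ge4).
\]
\end{defi}

Such a matrix has entries $O_\prec(n^{-\gamma})$ and, by the matrix Bernstein inequality, norm $O_\prec(1)$.

\subsection{Concentration of the logarithmic potential}
Let $D$ be a deterministic matrix, of arbitrary norm, whose singular values satisfy
\begin{equation}\label{eq:bulk}
\frac1n\sum_i\frac1{d_i^2+c_0^2}\ge1
\end{equation}
for a fixed $c_0>0$. This holds for $D=-wT$ whenever $w=1+o(1)$, because $\frac1n\sum(t_i^2+y/2)^{-1}\ge1+y/2$ for $y=y(1)$. For $\eta>0$ let $s>\eta$ be the unique solution of
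\[
1-\frac\eta s=\frac1n\sum_i\frac1{d_i^2+s^2},
\]
and put $\mu=s-\eta$ and $\Pi=(\V(D)-is)^{-1}$. With $\langle\cdot\rangle=\frac1{2n}\tr$ we have $\langle\Pi\rangle=i\mu$, $s\ge c_0$, $\|\Pi\|\le1/s$, $\mu\le1$, and
\begin{equation}\label{eq:stable}
1-\langle\Pi^2\rangle=\frac\eta s+\frac1n\sum_i\frac{2s^2}{(d_i^2+s^2)^2}\ge\frac\eta s+2s^2\Big(1-\frac\eta s\Big)^2\ge c .
\end{equation}
Let $R=(\V(X+D)-i\eta)^{-1}$, $g=\langle R\rangle$ and $R_{uv}=u^*Rv$. The regularized logarithmic potential and its deterministic counterpart are
\[
U_\eta(B)=\tfrac12\log\det(B^*B+\eta^2),\qquad\mathcal L_\eta(D)=\frac1n\sum_i\log(d_i^2+s^2)-\mu^2 .
\]
They satisfy $\partial_\eta U_\eta(X+D)=n\Im g$ and $\partial_\eta\mathcal L_\eta=2\mu$. Moreover $\mathcal L_{0+}(-wT)=\mathcal L(w)$.

\begin{prop}\label{prop:ll}
Assume (T) and \eqref{eq:bulk}. Let $u,v$ be deterministic unit vectors and $\xi>0$. Then
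\begin{align}
R_{uv}-\Pi_{uv}&\prec\min(n\eta,n^\gamma)^{-1/6}&&(n^{-1+\xi}\le\eta\le n),\label{eq:iso}\\
R_{uv}\prec1+\frac1{n\eta},\quad g-i\mu&\prec\frac1{n\eta}&&(0<\eta\le n),\label{eq:av}\\
U_\eta(X+D)-\tfrac n2\mathcal L_\eta(D)&\prec1&&(n^{-2}\le\eta\le n).\label{eq:pot}
\end{align}
\end{prop}

Estimate \eqref{eq:pot} takes the place of the concentration bound used in \cite{Jal}. The proof follows the cumulant method of \cite{HKR}. We give it in order to show that $\|D\|$ plays no role.

Write $W=\V(X)$. Sums over $(a,b)$ run over indices in opposite halves of $\{1,\dots,2n\}$. Let $\partial_{ab}$ be the Wirtinger derivative in $W_{ab}=\overline{W_{ba}}$, so that $\partial_{ab}R_{uv}=-R_{ua}R_{bv}$. The cumulant expansion reads
\begin{equation}\label{eq:cum}
\E W_{ab}F=\frac1n\E(\partial_{ba}+\kappa\partial_{ab})F+\sum_{r=2}^l\sum_{p+q=r}c^{ab}_{pq}\,\E\partial_{ab}^p\partial_{ba}^qF+\text{remainder},
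\end{equation}
where $|c^{ab}_{pq}|\le C\E|W_{ab}|^{r+1}\le Cn^{-3/2-\gamma(r-2)}$. It is exact for polynomials of degree $l$. By Taylor's formula the remainder is at most $Cn^{-\gamma l}\,\E\sup|\nabla^{l+1}F|$, with the supremum over $|W_{ab}|\le n^{-\gamma/2}$, plus a negligible contribution from larger values. A bound $R_{uv}\prec\phi$ with $\phi\le n^{\gamma/10}$ survives such a change of one entry, by the resolvent identity. In all uses below each derivative costs a factor of at most $\phi^3$. Hence the remainder is $O(n^{-Q})$ for any given $Q$ once $l$ is large.

\begin{proof}[Proof of Proposition \ref{prop:ll}]
Put $e=g-i\mu$ and
\begin{equation}\label{eq:E}
\mathcal E=\Pi(W+g)R=\Pi-R+e\,\Pi R .
\end{equation}

\emph{Step 1.} Let $\omega=\min(n\eta,n^\gamma)$. Suppose that $R_{uv}\prec\phi$ for all deterministic unit vectors, where $\phi\ge1$ and $\psi:=\phi^3\omega^{-1/6}\le1$. We claim that $\mathcal E_{uv}\prec\psi$.

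The Ward identity gives $\|Rv\|^2=\|R^*v\|^2=\Im R_{vv}/\eta\prec n\phi/\omega$. Let $u'=\Pi^*u$. In $\E|\mathcal E_{uv}|^{2p}$ write one factor as $\sum_{ab}\bar u'_aW_{ab}R_{bv}+gR_{u'v}$ and apply \eqref{eq:cum}. Both diagonal blocks of $R$ have trace $ng$, so the term $\partial_{ba}R_{bv}=-R_{bb}R_{av}$ cancels $gR_{u'v}$. The other factors are differentiated using the right side of \eqref{eq:E}, with $g$ viewed as an average of diagonal entries.

In each remaining term with $r=1$, summation over $a$ produces a resolvent entry in a deterministic direction. The sum over $b$ is then bounded by the Cauchy--Schwarz and Ward inequalities. So the coefficient of the undifferentiated power of $\mathcal E_{uv}$ is $O_\prec(\phi^3/\omega)=O_\prec(\psi^2)$.

Let $r\ge2$. Every derivative of $R_{bv}$ contains $R_{av}$ or $R_{bv}$, and
\[
\sum_{ab}|u'_a|(|R_{av}|+|R_{bv}|)\le Cn\|Rv\|\prec n^{3/2}(\phi/\omega)^{1/2}.
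\]
A derivative of $\mathcal E_{uv}$ of order $q\ge1$ is $O_\prec(\phi^{3q})$. The coefficient is therefore $O_\prec(\phi^{3r+1}\omega^{3/2-r})=O_\prec(\psi^{r+1})$, and at most $r$ factors $\mathcal E_{uv}$ or $\overline{\mathcal E_{uv}}$ have been differentiated. Altogether
\begin{equation}\label{eq:rec}
\E|\mathcal E_{uv}|^{2p}\le n^{o(1)}\sum_{j=0}^{2p-1}\psi^{j+1}\E|\mathcal E_{uv}|^{2p-1-j}+O(n^{-Q}).
\end{equation}
The claim follows by the inequalities of Young and Markov.

\emph{Step 2.} For $\eta\ge2$ we have $\|R\|,\|\Pi\|\le1/2$. Step 1 and the identity
\begin{equation}\label{eq:trace}
\langle\mathcal E\rangle=-e\,(1-\langle\Pi R\rangle)
\end{equation}
then give $e\prec\omega^{-1/6}$, and \eqref{eq:iso} follows from \eqref{eq:E}.

Since $\eta\Im R_{vv}$ increases with $\eta$ and $|\partial_\eta R_{uv}|\le(\Im R_{uu}\Im R_{vv})^{1/2}/\eta$, a bound $R_{uv}(\eta')\prec1$ implies
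\begin{equation}\label{eq:mono}
R_{uv}(\eta)\prec\eta'/\eta\qquad(\eta\le\eta').
\end{equation}
Let $\phi=n^{\min(\xi,\gamma)/100}$ and suppose that \eqref{eq:iso} holds at $\eta'$. For $\eta\in[\eta'/\phi,\eta']$ with $\eta\ge n^{-1+\xi}$, Step 1 applies with $\psi\le\phi^{-13}$. Insert $\langle\Pi R\rangle=\langle\Pi^2\rangle-\langle\Pi\mathcal E\rangle+e\langle\Pi^2R\rangle$ into \eqref{eq:trace}. By \eqref{eq:stable},
\[
|e|\prec\psi+\phi|e|^2 .
\]
By Lipschitz continuity this holds simultaneously for all these $\eta$. Since $e$ is continuous and $e(\eta')\prec\psi$, we get $e\prec\psi$ throughout. Then \eqref{eq:E} gives $R_{uv}\prec1$. Repeating the argument with $\phi=1$ gives \eqref{eq:iso} on this interval. A bounded number of such steps proves \eqref{eq:iso}. As $\xi$ is arbitrary, \eqref{eq:mono} gives the first part of \eqref{eq:av}.

\emph{Step 3.} Let $\eta\ge n^{-1+\xi}$, and now put $\psi=1/(n\eta)$. We expand $\E|\langle\mathcal E\rangle|^{2p}$, using
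\[
\langle\mathcal E\rangle=\frac1{2n}\sum_{ab}W_{ab}(R\Pi)_{ba}+g\langle R\Pi\rangle .
\]
For bounded deterministic $B$, every derivative of $\langle BR\rangle$ contains an entry of $RBR/n$. By the Ward identity all derivatives of $\langle\mathcal E\rangle$ are thus $O_\prec(\psi)$. Moreover $\|R\|_{HS}^2\prec n/\eta$ and $\|RBR\|_{HS}\le C\|R\|_{HS}/\eta$. So, in quadratic mean over $(a,b)$, the entries $R_{ab}$ and $(R\Pi)_{ab}/\|\Pi\|$ are $O_\prec(\psi^{1/2})$, and $\partial_{ab}\langle\mathcal E\rangle$ is $O_\prec(\psi^{3/2})$.

Consider a term in which $j$ of the other $2p-1$ factors are differentiated.
\begin{itemize}
\item For $r=1$, after the same cancellation as before, its coefficient is $O_\prec(\psi^{j+1})$ by the Cauchy--Schwarz inequality.
\item For $r=2$, the term contains a first derivative of $\langle\mathcal E\rangle$ or of its conjugate, or an entry of $R$ or $R\Pi$ with indices $\{a,b\}$. Its coefficient is $O_\prec(n^{-1/2}\|\Pi\|\psi^{j+1/2})$.
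\item For $r\ge3$ we have $|c_{pq}^{ab}|\le Cn^{-2}$, so the coefficient is $O_\prec(n^{-1}\|\Pi\|\psi^j)$.
\end{itemize}
Since $\|\Pi\|\le\min(1/c_0,1/\eta)$, all coefficients are $O_\prec(\psi^{j+1})$. As in \eqref{eq:rec} we obtain $\langle\mathcal E\rangle\prec\psi$. Now \eqref{eq:trace}, \eqref{eq:iso} and \eqref{eq:stable} give $e\prec\psi$. For smaller $\eta$ the bound follows from the first part of \eqref{eq:av}, as $\xi$ is arbitrary.

Finally, at $\eta=n$ both terms in \eqref{eq:pot} equal $U_n(D)+O_\prec(1)$, by Weyl's inequality. Integrating \eqref{eq:av} over $\eta$ gives \eqref{eq:pot}.
\end{proof}

We also need a weak bound on the smallest singular value at its natural scale. The proof uses distances between columns, as in \cite{RV}.

\begin{lem}\label{lem:small}
Assume (T) and \eqref{eq:bulk}. For fixed $0<\theta<1/2$,
\[
\PP\big(s_{\min}(X+D)\le n^{-1-\theta}\big)\le n^{-\theta+o(1)}.
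\]
\end{lem}

\begin{proof}
Let $B=X+D$ and $\eta=1/n$. Work on the event that all entries of $R$ are at most $n^\xi$ in modulus and that $\|Bv\|\le n^{-1-\theta}$ for the lowest singular vector $v$. Then $|v_j|^2\le2\eta\Im R_{n+j,n+j}\le2n^{\xi-1}$. So at least $n^{1-\xi}/4$ indices satisfy $|v_j|^2\ge1/(2n)$.

For each $j$ let $u$ be a unit vector orthogonal to all other columns of $B$, chosen as a function of these columns, and put $\alpha_j=u^*Be_j$. For the indices just found, $|\alpha_j|\le\|Bv\|/|v_j|\le2n^{-1/2-\theta}$. The identity $(u,0)=R(-i\eta u,\bar\alpha_je_j)$ and the Ward identity then give $\|u\|_\infty\le Cn^{\xi-1/2}$.

For fixed $j$, condition on the other columns. The real or the imaginary part of $\sqrt n\alpha_j$ has variance at least $1/2$. By the Berry--Esseen theorem, the bounds on $\alpha_j$ and $\|u\|_\infty$ hold together with probability at most $C(n^{-\theta}+n^{\xi-1/2})$. Markov's inequality for the number of such $j$ proves the claim, since $\xi$ is arbitrary.
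\end{proof}

\subsection{The resolvent and its transpose}
The next lemma will allow us to change $\E x^2$. It is the only place where the two alternatives in Theorem \ref{thm:main} enter. For bounds of this kind for a single i.i.d.\ matrix, see \cite{CES,CEX}. We only need a bound in expectation, and positivity lets us close the estimate after one expansion.

\begin{lem}\label{lem:two}
Assume (T). Suppose that $\kappa\le1-c$, or that \eqref{eq:phase} holds. Let $R,R'$ be the resolvents for $D=-w_1T$ and $D=-w_2T$ at $\eta=n^{-1-\beta}$, where $w_j=1+O(n^{-1/2})$ and $0<\beta<1$. Then
\[
\E\big|\tfrac1n\tr(RE_1R'^{\,\mathsf T}E_2)\big|\le n^{4\beta+o(1)} .
\]
\end{lem}

\begin{proof}
Let $\eta_0=n^{-1+\beta}$. Let $R_1$ be the resolvent at $(w_1,\eta_1)$ and $R_2$ the transposed resolvent at $(w_2,\eta_2)$, where $\eta_j\in[\eta_0,1]$. Denote their approximations from \eqref{eq:iso} by $\Pi_1,\Pi_2$. For deterministic matrices of norm at most one, set
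\[
\mathcal T(B_1,B_2)=\tfrac1n\tr R_1B_1R_2B_2,\qquad\mathcal N(B)=\tfrac1n\big\||R_1|^{1/2}B|R_2|^{1/2}\big\|_{HS}^2 .
\]
Let $\Psi\le2n^2$ be the supremum of $\E\mathcal N(B)$ over $B,w_j,\eta_j$. Since resolvents are normal, $|\mathcal T(B_1,B_2)|^2\le\mathcal N(B_1)\mathcal N(B_2^*)$. Also $|R(\eta)|\le n^{2\beta}|R(\eta_0)|$. It thus suffices to show $\Psi\le n^{o(1)}$.

Functional calculus gives
\[
|R(\eta_j)|\le C+C\sum_{l\ge0,\ 2^l\eta_j\le1}\Im R(2^l\eta_j),
\]
and $R^*=-JRJ$ with $J=E_1-E_2$. Hence $|R_j|_{vv}\prec1$ and
\begin{equation}\label{eq:Psi}
\Psi\le n^{o(1)}\big(1+\sup|\E\mathcal T|\big).
\end{equation}
Put $Y=R_1B_1R_2$ and $B=B_2\Pi_1$. By \eqref{eq:E} and \eqref{eq:av},
\[
\E\mathcal T(B_1,B_2)=-\tfrac1n\E\tr\big((W+g_1)YB\big)+O_\prec(1+n^{-\beta}\Psi).
\]
Apply \eqref{eq:cum} to $\frac1n\sum_{ab}W_{ab}(YB)_{ba}$. Every derivative of $(YB)_{ba}$ is a sum of products of resolvent entries and exactly one entry of $Y$. We have
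\[
|Y_{uv}|^2\le|R_1|_{uu}|R_2|_{vv}\,n\mathcal N(B_1).
\]
So the terms with $r\ge2$ contribute $O_\prec(\Psi^{1/2})$. For $r=1$ we have
\begin{align*}
-\partial_{ba}(YB)_{ba}&=(R_1)_{bb}(YB)_{aa}+Y_{ba}(R_2B)_{ba},\\
-\partial_{ab}(YB)_{ba}&=(R_1)_{ba}(YB)_{ba}+Y_{bb}(R_2B)_{aa}.
\end{align*}
The first of these four terms cancels the term with $g_1$. The second and third give $n^{-2}$ times traces containing $R_1$, $R_2$ and one of $R_1^{\mathsf T},R_2^{\mathsf T}$. In cyclic order, two of the three neighbouring pairs consist of a resolvent and a transposed resolvent. Split each resolvent into square roots, and use the Hilbert--Schmidt norm for these two pairs and the operator norm for the third. The expectation is at most $C\Psi/(n\eta_0)$. In the fourth term we replace $R_2B$ by $\Pi_2B$, using \eqref{eq:iso}. This yields
\begin{multline}\label{eq:system}
\E\mathcal T(B_1,B_2)=\kappa\sum_{\alpha=1,2}\tfrac1n\tr(E_\alpha\Pi_2B_2\Pi_1)\,\E\mathcal T(B_1,E_{3-\alpha})\\
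+O_\prec(1+\Psi^{1/2}+n^{-c}\Psi).
\end{multline}

The choices $B_2=E_1,E_2$ give a $2\times2$ linear system. For $\alpha'=1,2$,
\begin{equation}\label{eq:rows}
\sum_\alpha\tfrac1n|\tr E_\alpha\Pi_2E_{\alpha'}\Pi_1|\le\tfrac1n\|\Pi_2E_{\alpha'}\|_{HS}\|E_{\alpha'}\Pi_1\|_{HS}\le1 .
\end{equation}
If $\kappa\le1-c$, the system therefore has a bounded inverse. Otherwise $\kappa\ge1/2$ and \eqref{eq:phase} holds. Put
\[
m_i=\prod_{j=1,2}\frac1{|w_j|^2t_i^2+s_j^2},\qquad p=\frac{s_1s_2}n\sum_im_i,\qquad q=\frac{|w_1w_2|}n\sum_it_i^2m_i,
\]
and $\varphi=\varphi_0+\arg(w_1w_2)$. The singular value decomposition of $T$ shows that the matrix of the system is
\[
\begin{pmatrix}1-\kappa qe^{i\varphi}&\kappa p\\\kappa p&1-\kappa qe^{-i\varphi}\end{pmatrix}.
\]
Here $p+q\le1$ by \eqref{eq:rows}, and $q\ge c$ by \eqref{eq:sigma} and $s_j\le2$. The determinant is
\[
(1-\kappa q)^2-\kappa^2p^2+2\kappa q(1-\cos\varphi)\ge c,
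\]
so the inverse is again bounded.

In both cases, \eqref{eq:system} bounds $\E\mathcal T$ by its error term, first for $B_2=E_1,E_2$ and then for all $B_2$. With \eqref{eq:Psi} we obtain $\Psi\le n^{o(1)}(1+\Psi^{1/2}+n^{-c}\Psi)$. Hence $\Psi\le n^{o(1)}$.
\end{proof}

\subsection{Comparison on a random grid}
Fix a real function $f\in\mathcal C_c^\infty(\C)$ and put $w(\zeta)=1+\zeta/\sqrt{n\sigma}$. For a matrix $Y$ let $\zeta_i$ be the zeros of $\det(Y-w(\zeta)T)$. Then
\[
S(Y):=\sum_if(\zeta_i)=\frac1{2\pi}\int\Delta f(\zeta)\,U_0(Y-w(\zeta)T)\,d\zeta .
\]
As in \cite{Jal}, let $\Gamma=n^{-\alpha}(\mathbb Z^2+\upsilon)\subset\C$, where $\upsilon$ is uniform on $[0,1]^2$ and independent of all matrices. For $\eta\ge0$ define
\[
S_\eta(Y)=\frac{n^{-2\alpha}}{2\pi}\sum_{\zeta\in\Gamma}\Delta f(\zeta)\,U_\eta(Y-w(\zeta)T).
\]
This sum has polynomially many terms and bounded total weight. So the pointwise estimates above hold at all its points at once.

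\begin{lem}\label{lem:grid}
If the entries of $Y$ have bounded second moments, then $\E|S(Y)-S_0(Y)|\le Cn^{2-\alpha}$. If $Y$ satisfies (T), $\alpha\ge2$ and $n^{-2}\le\eta\le n^{-1}$, then $S_\eta(Y)\prec1$.
\end{lem}

\begin{proof}
Let $\varphi(\zeta)=\Delta f(\zeta)U_0(Y-w(\zeta)T)$. Each cell of $n^{-\alpha}\mathbb Z^2$ contains one uniformly distributed point of $\Gamma$. By the $L^1$ Poincar\'e inequality on the cells, the mean of $|S-S_0|$ over $\upsilon$ is at most $Cn^{-\alpha}\|\nabla\varphi\|_{L^1}$. We have
\[
U_0(Y-w(\zeta)T)=\log|\det T|-\tfrac n2\log(n\sigma)+\sum_i\log|\zeta-\zeta_i|
\]
and $\|T^{\pm1}\|\le Cn^K$. Hence $\|\nabla\varphi\|_{L^1}\le Cn\log(n+\|Y\|)$, which gives the first claim.

By \eqref{eq:pot} and $\mu\le1$, we may replace $U_\eta$ in $S_\eta$ by $\frac n2\mathcal L(w(\zeta))$ with an error $O_\prec(1)$. The result is a Riemann sum, within $o(1)$ of $\frac1{\pi\sigma}\int f(\zeta)\mathcal L_{w\bar w}(w(\zeta))d\zeta=O(1)$.
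\end{proof}

The last ingredient is a theorem of Tao and Vu \cite[Theorem 2.1]{TV08}. If $X$ has i.i.d.\ entries, then for all $K',Q$ there is $B$ such that
\begin{equation}\label{eq:TV}
\PP\big(s_{\min}(X+D)\le n^{-B}\big)\le Cn^{-Q}\qquad\text{for all deterministic }D\text{ with }\|D\|\le n^{K'} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We show that $\E S(X)^k$ converges to the corresponding moment of the Ginibre point process, for all $f$ and $k$. This suffices. Indeed, polarization gives the mixed moments, and hence \eqref{eq:def} for tensor products of smooth functions. General $F$ follow by approximation. The rotation by $\arg w_0$ leaves $\mathcal D_k$ unchanged. All estimates will be uniform in $Z$.

\emph{Step 1: Truncation and matching.} Choose $\gamma>0$ so small that $q=n^{1/2-\gamma}$ satisfies $q^{-4-\delta}\le n^{-2-\gamma}$. Let $\Omega$ be the union of $\{|\chi|>q\}$ and an independent event of probability $q^{-4-\delta}$. Then $\E[|\chi|^2\mid\Omega]\le Cq^2$. On $\Omega$, replace $\chi$ by an independent variable bounded by $Cq$ that has the same conditional mean and covariance matrix. An affine image of two random signs will do.

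Applied to all entries, this yields a matrix $\hat X$ satisfying (T) with $\kappa=\E\chi^2$. The number of altered entries is dominated by a binomial variable with mean $O(n^{-\gamma})$.

Let $\eps\le\gamma$ be small enough for Proposition \ref{prop:gauss} to apply to all orders up to $k$. Put
\[
t=n^{-\eps},\qquad\beta=\eps/10,\qquad\eta=n^{-1-\beta},\qquad\alpha=4k+3 .
\]
Let $A_{ab}=\xi_{ab}\hat X_{ab}$, where the independent variables $\xi_{ab}$ equal $(1+t)^{3/2}$ with probability $(1+t)^{-3}$ and $0$ otherwise. Let $G^\theta$ have independent centered Gaussian entries with $\E|G^\theta_{ab}|^2=1$ and $\E(G_{ab}^\theta)^2=\theta$. Define
\[
X^\theta=(1+t)^{-1/2}\big(A+\sqrt{t/n}\,G^\theta\big),\qquad0\le\theta\le\kappa .
\]
The matrices $A$ and $X^\theta$ satisfy (T). The mixed moments of the entries of $X^\kappa$ and $\hat X$ agree up to order three, and differ by $O(tn^{-2})$ in order four. Approximate matching of this kind comes from \cite{EYY}.

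\emph{Step 2: Regularization.} Let $(Y,\hat Y)$ be $(X,\hat X)$ or $(X^0,X^0)$. We claim
\begin{equation}\label{eq:reg}
\|S(Y)-S_\eta(\hat Y)\|_{L^k}\le n^{-c}.
\end{equation}
Both variables are $O(n\log n)$ in $L^{2k}$, so we may discard events of probability $O(n^{-4k})$. Fix a small $\xi>0$. For a large constant $B$ we may then assume the following, where $w=w(\zeta)$ runs over the grid points in the support of $f$.
\begin{itemize}
\item $|S(Y)-S_0(Y)|\le1/n$, by Lemma \ref{lem:grid}.
\item $Y-\hat Y$ has rank at most $B$, and $\|Y-wT\|,\|\hat Y-wT\|\le n^B$.
\item $s_{\min}(Y-wT)\ge n^{-B}$. For $X$ this is \eqref{eq:TV}. For $X^0$ it follows from the Gaussian small ball bound for the distance of each column to the span of the others.
\item $\Im g(1/n)\le n^\xi$ for $\hat Y-wT$, by \eqref{eq:av}.
\end{itemize}
By interlacing, the singular values $s_i$ of $Y-wT$ satisfy $\sum_i(1+n^2s_i^2)^{-1}\le n^\xi+B$, and
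\[
|U_\eta(Y-wT)-U_\eta(\hat Y-wT)|\le C\log n\cdot\mathbf 1_{Y\ne\hat Y}.
\]
The quantity $(1+n^2s^2)\log(1+\eta^2/s^2)$ is at most $C\log n$ for $s\ge n^{-B}$, and at most $2n^{-\beta}$ for $s\ge n^{-1-\beta/2}$. Therefore
\[
|U_0(Y-wT)-U_\eta(\hat Y-wT)|\le n^{2\xi}\big(n^{-\beta}+\mathbf 1_{Y\ne\hat Y}+\mathbf 1_{s_{\min}(\hat Y-wT)\le n^{-1-\beta/2}}\big).
\]
Lemma \ref{lem:small} and Minkowski's inequality give \eqref{eq:reg} if $\xi$ is small enough. Since $S_\eta(\hat Y)\prec1$, we conclude that $\E S(Y)^k=\E S_\eta(\hat Y)^k+o(1)$.

\emph{Step 3: Comparison.} Condition on $\Gamma$ and replace the entries of $\hat X$ by those of $X^\kappa$, one at a time. All intermediate matrices satisfy (T), so $S_\eta\prec1$ and the resolvent entries are $O_\prec(n^\beta)$. Both bounds persist if one entry is replaced by any number of modulus at most $n^{-\gamma/2}$. We have
\[
\frac{\partial U_\eta}{\partial X_{ab}}=\frac12R_{n+b,a},\qquad\frac{\partial^2U_\eta}{\partial X_{ab}^2}=-\frac12R_{n+b,a}^2,
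\]
and each further derivative adds one resolvent entry. Thus the derivatives of $S_\eta^k$ up to order five are $O_\prec(n^{5\beta})$. Taylor expansion around the value $0$ of the entry shows that each replacement changes $\E S_\eta^k$ by at most $n^{5\beta+o(1)}(tn^{-2}+n^{-2-\gamma})$. Summing over the $n^2$ entries,
\[
\E S_\eta(\hat X)^k=\E S_\eta(X^\kappa)^k+o(1).
\]

Next we deform the Gaussian component. A similar device changes the variance profile of Hermitian band matrices in \cite{XYYY}. Gaussian integration by parts gives
\[
\frac d{d\theta}\E S_\eta(X^\theta)^k=\frac t{n(1+t)}\Re\sum_{a,b=1}^n\E\frac{\partial^2S_\eta^k}{\partial X_{ab}^2}(X^\theta).
\]
The sum over $a,b$ only produces expressions
\[
\sum_{a,b}R_{n+b,a}R'_{n+b,a}=\tr(RE_1R'^{\,\mathsf T}E_2)
\]
for resolvents at two grid points, multiplied by powers of $S_\eta\prec1$. The entries of $X^\theta$ satisfy $0\le n\E x^2\le\E\chi^2$, so Lemma \ref{lem:two} applies. It bounds the derivative by $tn^{4\beta+o(1)}=o(1)$. Together with Step 2, this proves
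\[
\E S(X)^k=\E S(X^0)^k+o(1).
\]

\emph{Step 4: The Gaussian model.} The zeros for $X^0$ are those of $\det(A+\sqrt\tau G-w\tilde T)$, where $\tilde T=\sqrt{1+t}\,T$. We check that, with overwhelming probability, $(A,\tilde T)$ satisfies the hypotheses of Proposition \ref{prop:gauss} with $\varsigma=\sigma+o(1)$.

We have $\|A\|\prec1$. Let $|w-1|\le n^{-1/3}$, let $\eta$ vary again, and apply Proposition \ref{prop:ll} to $A$ and $D=-w\tilde T$. The function
\[
\ell(\eta^2,w)=2U_\eta(A+D)-n\eta^2/t
\]
has derivative $2n(\Im g-\eta/t)$. Since $c_0-\eta\le\mu\le1$, \eqref{eq:av} places its maximum in $[ct,2t]$. In particular $x_*\ge n^{-3\eps}$.

The deterministic function $\mathcal L_\eta(D)-\eta^2/t$ also has its maximum in this interval, at the point where $\mu=\eta/t$. There the equation for $s$ becomes
\[
\frac1n\sum_i\frac1{(1+t)|w|^2t_i^2+s^2}=\frac1{1+t}.
\]
So $s^2=(1+t)y(w)$ and $\mu^2+\eta^2/t=y(w)$. By \eqref{eq:pot},
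\[
L(w)=n\mathcal L(w)+n\log(1+t)+O_\prec(1).
\]
Apply the five-point discrete Laplacian with step $n^{-1/3}$ to both sides. The third derivatives of $L$ are $O_*(n)$ by Lemma \ref{lem:stab}, and those of $\mathcal L$ are bounded. Hence $\varsigma=\sigma+O_*(n^{-1/3})$.

Now condition on $A$. By Proposition \ref{prop:gauss}, the correlation functions of orders up to $k$ converge locally uniformly to those of the Ginibre point process. Since $|S|\le Cn$, the exceptional matrices $A$ do not contribute. Thus $\E S(X^0)^k$ has the required limit.
\end{proof}

It remains to deduce the results for a random second factor.

\begin{proof}[Proof of Corollary \ref{cor:random}]
For $y>0$ the summands in \eqref{eq:rho} are bounded continuous functions of $z_i$. The first sum is strictly decreasing in $y$. Its limit exceeds $1$ for small $y$, because $|w_0|^2<\int z^2d\nu$. Hence $y_Z(w_0)$ and $\rho_Z(w_0)$ converge in probability to positive limits, the second of which is $\rho$.

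After enlarging $K$, the matrix $Z$ is $K$-regular at $w_0$ with probability tending to one. Apply Theorem \ref{thm:main} conditionally on $Z$. Changing the density by a factor $1+o(1)$ does not affect \eqref{eq:def}. The claim follows because the Ginibre point process is determined by its correlation functions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prod}]
Fix $k$ and let $Z=X^{(2)}\cdots X^{(m)}$. By \eqref{eq:TV} and Markov's inequality, there is $K$ such that $\|Z^{\pm1}\|\le n^K$ with probability $1-O(n^{-k-1})$.

By \cite{AGT}, the mean distribution of the squared singular values of $Z$ converges to a Fuss--Catalan law. If $\nu$ is the corresponding law of the singular values, then $b(u)=\int u(u+z^2)^{-1}d\nu$ satisfies $1-b(u)=b(u)^m/u$ for $u>0$. Changing one row of one factor changes $Z$ by rank at most one. By interlacing and McDiarmid's inequality, the empirical distribution is within $o(1)$ of $\nu$ in the L\'evy metric with overwhelming probability.

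For $\nu$, the first equation in \eqref{eq:rho} reads $b(|w|^2/y)=1-y$. This gives $(1-y)^m=|w|^2$, and hence the density $\rho^m$. As in the previous proof, after enlarging $K$ the matrix $Z$ is $K$-regular at $w_0$, with $\rho_Z(w_0)=\rho^m(w_0)+o(1)$, outside an event of probability $O(n^{-k-1})$. The sum in \eqref{eq:def} is $O(n^k)$, so this event is negligible. Theorem \ref{thm:main}, applied conditionally on $Z$, completes the proof.
\end{proof}

\begin{thebibliography}{XYYY}
\bibitem[AB]{AB} G. Akemann, Z. Burda, \emph{Universal microscopic correlation functions for products of independent Ginibre matrices}, J. Phys. A 45 (2012).
\bibitem[AGT]{AGT} N. Alexeev, F. G\"otze, A. Tikhomirov, \emph{On the asymptotic distribution of singular values of products of large rectangular random matrices}, arXiv:1012.2586.
\bibitem[CES]{CES} G. Cipolloni, L. Erd\H os, D. Schr\"oder, \emph{Mesoscopic central limit theorem for non-Hermitian random matrices}, arXiv:2210.12060.
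\bibitem[CEX]{CEX} G. Cipolloni, L. Erd\H os, Y. Xu, \emph{Optimal decay of eigenvector overlap for non-Hermitian random matrices}, arXiv:2411.16572.
\bibitem[DY]{DY} S. Dubova, K. Yang, \emph{Bulk universality for complex eigenvalues of real non-symmetric random matrices with iid entries}, arXiv:2402.10197.
\bibitem[EKS]{EKS} A. Edelman, E. Kostlan, M. Shub, \emph{How many eigenvalues of a random matrix are real?}, J. Amer. Math. Soc. 7 (1994).
\bibitem[EYY]{EYY} L. Erd\H os, H.-T. Yau, J. Yin, \emph{Universality for generalized Wigner matrices with Bernoulli distribution}, J. Comb. 2 (2011).
\bibitem[GNT]{GNT} F. G\"otze, A. Naumov, A. Tikhomirov, \emph{Local laws for non-Hermitian random matrices and their products}, Random Matrices Theory Appl. 9 (2020).
\bibitem[GT]{GT} F. G\"otze, A. Tikhomirov, \emph{On the asymptotic spectrum of products of independent random matrices}, arXiv:1012.2710.
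\bibitem[Gre]{Gre} J. Grela, \emph{Diffusion method in random matrix theory}, J. Phys. A 49 (2016).
\bibitem[HKR]{HKR} Y. He, A. Knowles, R. Rosenthal, \emph{Isotropic self-consistent equations for mean-field random matrices}, Probab. Theory Related Fields 171 (2018).
\bibitem[Jal]{Jal} J. Jalowy, \emph{Rate of convergence for products of independent non-Hermitian random matrices}, arXiv:1912.09300.
\bibitem[KOV]{KOV} P. Kopel, S. O'Rourke, V. Vu, \emph{Random matrix products: universality and least singular values}, Ann. Probab. 48 (2020).
\bibitem[LW1]{LW1} D.-Z. Liu, Y. Wang, \emph{Universality for products of random matrices I: Ginibre and truncated unitary cases}, Int. Math. Res. Not. (2016).
\bibitem[LW2]{LW2} D.-Z. Liu, Y. Wang, \emph{Phase transitions for infinite products of large non-Hermitian random matrices}, arXiv:1912.11910.
\bibitem[MO]{MO} A. Maltsev, M. Osman, \emph{Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries}, arXiv:2310.11429.
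\bibitem[Nem]{Nem} Y. Nemish, \emph{Local law for the product of independent non-Hermitian random matrices with independent entries}, Electron. J. Probab. 22 (2017).
\bibitem[OS]{OS} S. O'Rourke, A. Soshnikov, \emph{Products of independent non-Hermitian random matrices}, Electron. J. Probab. 16 (2011).
\bibitem[Osm]{Osm} M. Osman, \emph{Bulk universality for real matrices with independent and identically distributed entries}, arXiv:2402.04071.
\bibitem[RV]{RV} M. Rudelson, R. Vershynin, \emph{The Littlewood--Offord problem and invertibility of random matrices}, Adv. Math. 218 (2008).
\bibitem[TV08]{TV08} T. Tao, V. Vu, \emph{Random matrices: the circular law}, Commun. Contemp. Math. 10 (2008).
\bibitem[TV15]{TV15} T. Tao, V. Vu, \emph{Random matrices: universality of local spectral statistics of non-Hermitian matrices}, Ann. Probab. 43 (2015).
\bibitem[XYY]{XYY} H. Xi, F. Yang, J. Yin, \emph{Local circular law for the product of a deterministic matrix with a random matrix}, Electron. J. Probab. 22 (2017).
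\bibitem[XYYY]{XYYY} C. Xu, F. Yang, H.-T. Yau, J. Yin, \emph{Bulk universality and quantum unique ergodicity for random band matrices in high dimensions}, Ann. Probab. 52 (2024).
\end{thebibliography}
\end{document}
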